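\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bB}{\mathbf B}
\newcommand{\bff}{\mathbf f}
\newcommand{\sx}{\mathsf x}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[]{Rankin--Selberg gamma factors, geometric crystals and the Braverman--Kazhdan kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Braverman--Kazhdan kernel of the tensor product representation, that is, the invariant distribution on $GL(n,F)\times GL(m,F)$ which acts on irreducible representations by the Rankin--Selberg gamma factor. The result holds for all $m,n$ and every $p$-adic field $F$. On the regular set the kernel is an exponential integral over the quotient of the torus of $n\times m$ matrices by the birational action of $S_n\times S_m$ introduced by Braverman and Kazhdan (2000), with the volume form divided by two Krylov determinants. We show that descent from the torus without these determinants gives the wrong distribution whenever $m,n\ge2$. We also prove that the kernel is locally constant on a dense Zariski open set, and that for $m=n=2$ it is not locally integrable.
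\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Godement--Jacquet theory of standard $L$-functions~\cite{gj} rests on the function $\psi(\tr g)$. It is the kernel of the Fourier transform on matrices, and it acts on irreducible representations of $GL(n)$ by the standard gamma factor. Braverman and Kazhdan~\cite{bk} proposed that there is a similar theory for any reductive group and suitable representation $\rho$ of its dual group. Its basic local object is the invariant distribution which acts by the gamma factor attached to $\rho$. When the gamma factors are known, this distribution can be defined spectrally. The problem is to write it down.

Over $p$-adic fields this has been done in few cases. Apart from the standard representation, there are formulas for tori~\cite{bk,ngo} and for the standard representation attached to $GL(1)\times Sp(2n)$~\cite{jlz}. Luo and Ng\^o~\cite{ln} treat all $\rho$ for $SL(2)$ and $GL(2)$ in odd residual characteristic. The spherical part is known in general~\cite{luo1}. See~\cite{luo} for a recent survey.

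The main example in~\cite{bk} is the tensor product for $GL(n)\times GL(m)$. Here the kernel of the diagonal torus is the integral of $\psi(\sum x_{ij})$ over the matrices $X=(x_{ij})$ with prescribed row and column products. Braverman and Kazhdan construct a birational action of $S_n\times S_m$ on such matrices, see also~\cite{bek,et}, and propose to obtain the kernel of the group by descent along this action. They state that the resulting gamma function can be checked to be `almost' that of Jacquet, Piatetski-Shapiro and Shalika~\cite{jpss}. On the other hand, L.~Lafforgue observed that for the symmetric square in rank one the kernels of tori do not patch to the correct kernel, see~\cite[\S1.1]{ln}. As far as we know, no formula for the tensor product kernel has been proved in general rank.

In this paper we give one. Let $E(x)$ be the lower bidiagonal matrix with diagonal $x$ and ones below the diagonal. Let $B$ be the product of the matrices $E(x)$ over the columns of $X$, and $B'$ the product over the rows. Define the {\em Krylov determinants}
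$$D=\det(e_1,Be_1,\ldots,B^{n-1}e_1),\qquad D'=\det(e_1,B'e_1,\ldots,B'^{\,m-1}e_1).$$
They are invariant under the birational action. Let $\Y_c$ be the part of the quotient on which $(B,B')$ has given characteristic polynomials $c$, and let $\omega_c$ be the volume form it inherits from $\bigwedge dx_{ij}/x_{ij}$. We prove the following.

(a) The kernel is supported on $\det g=\det g'$. On regular pairs $(g,g')$ with characteristic polynomials $c$ it is
\begin{equation}\label{main}
|\det g|^{(m+n-2)/2}\int_{\Y_c(F)}\psi\Big(\sum_{ij}x_{ij}\Big)\frac{|\omega_c|}{|DD'|},
\end{equation}
where the integral is the eventually constant limit of its truncations (Theorem~\ref{kernel}). This holds as an identity of distributions on the regular set, and pointwise on a dense Zariski open set, where the kernel is locally constant (Theorem~\ref{smooth}). A less symmetric formula holds for all test functions (Theorem~\ref{alltest}).

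(b) If $m,n\ge2$, the integral without the factor $|DD'|^{-1}$ is not the kernel, even after multiplication by a function of $|\det g|$ (Theorem~\ref{fail}).

(c) For $m=n=2$ the kernel is neither locally integrable nor smooth on the regular semisimple set (Corollary~\ref{two}), contrary to the general expectation recorded in~\cite[\S1.1]{ln}.

There is no restriction on the residual characteristic. We do not consider archimedean fields, or the lifting and Poisson summation conjectures of~\cite{bk}.

The map $X\mapsto(B,B')$ is the matrix form of the geometric RSK correspondence of Kirillov~\cite{ki} and Noumi and Yamada~\cite{ny}. O'Connell, Sepp\"al\"ainen and Zygouras~\cite{osz} factored that correspondence into local moves, computed its Jacobian and its effect on the exponent, and deduced Stade's archimedean integrals. We use their technique to convert the local functional equation of~\cite{jpss} into an integral over $X$. The passage from Whittaker functions to conjugacy classes combines the unipotent crystals of Berenstein and Kazhdan~\cite{bek} with Fourier inversion on the mirabolic subgroup, and the Krylov determinants arise as its Jacobian. In rank one they reduce to the multiplier in the Lafforgue transform of~\cite{ln}; compare also the transfer operators of Sakellaridis~\cite{sa}.

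The sections are arranged as follows.

$\bullet$ Section~\ref{s2} defines the kernel and collects facts about Whittaker functions.

$\bullet$ In Section~\ref{s3} we factor $B$ in terms of $B'$ and compute a Jacobian by local moves.

$\bullet$ In Section~\ref{s4} we express the gamma factor as an integral over $X$.

$\bullet$ Section~\ref{s5} describes the birational action and identifies the quotient.

$\bullet$ In Section~\ref{s6} we prove (a) and (c), and in Section~\ref{s7} we prove (b).

\section{Gamma factors and Whittaker functions}\label{s2}

Let $F$ be a finite extension of $\mathbb Q_p$, with integers $\cO$, maximal ideal $\mathfrak p$ and residue field of order $q$. Let $\psi$ be an additive character which is trivial on $\cO$ but not on $\mathfrak p^{-1}$. We give $\cO$ volume one, so that a top degree form $\omega$ on a variety defines a measure $|\omega|$ on its $F$-points. Birational varieties have the same points up to null sets. We write $d^\times x=dx/|x|$, and $\|\cdot\|$ for the maximum norm.

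Let $G_r=GL(r,F)$, let $U_r$ be its upper unitriangular subgroup, and let $Q_r$ be the stabilizer of $e_1$. We embed $G_{r-1}$ in $Q_r$ by $h\mapsto\diag(1,h)$, and put $u_y=\left(\begin{smallmatrix}1&y\\0&I\end{smallmatrix}\right)$ for a row vector $y$. The Haar measures are $|\det g|^{-r}\prod dg_{ij}$ and $\prod du_{ij}$. Lower triangular matrices represent almost all of $U_r\bs G_r$, and the quotient measure is
\begin{equation}\label{meas}
dh=\prod_j|h_{jj}|^{j-1-r}\prod_{i\ge j}dh_{ij}.
\end{equation}
This also gives the right invariant measure on $U_r\bs Q_r=U_{r-1}\bs G_{r-1}$. Let $\kappa_z^{-1}$ be the identity matrix with its first column replaced by $z$. Substituting $h=p\kappa_z$ in \eqref{meas}, so that $z=h^{-1}e_1$, gives
\begin{equation}\label{fib}
\int_{U_r\bs G_r}H(h)|\det h|^{-1}dh=\int_{F^r}\int_{U_r\bs Q_r}H(p\kappa_z)\,dp\,dz .
\end{equation}

Put $\chi(u)=\sum_iu_{i,i+1}$ and $\theta(u)=\psi(-\chi(u))$. A {\em $\theta$-Whittaker function} is a function $W$, right invariant under some compact open subgroup $K$, with $W(ug)=\theta(u)W(g)$. There is a constant $A$, depending only on $K$, such that for $a$ diagonal and $k\in GL(r,\cO)$,
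\begin{equation}\label{supp}
W(uak)\ne0\quad\Longrightarrow\quad|a_i|\le A|a_{i+1}|\quad\text{for all }i<r.
\end{equation}
The next two lemmas are forms of a standard Fourier inversion, compare~\cite{lm,bp}. We prove them because we need their exact form.

\begin{lem}\label{inv}
For $\varphi\in C_c^\infty(Q_r)$,
$$\varphi(1)=\int_{U_r\bs Q_r}\Big(\int_{U_r}\varphi(p^{-1}up)\theta(u)^{-1}du\Big)dp,$$
and the outer integral converges absolutely.
\end{lem}
\begin{proof}
We use induction on $r$, the case $r=1$ being trivial. If $\varphi$ is left invariant under a compact open subgroup $K$, it is a multiple of the matrix coefficient $\langle R(p)\varphi,1_K\rangle$ of the right regular representation of $Q_r$. By polarization we may therefore assume that $\varphi$ is positive definite. The inner integral is then nonnegative, since it can be taken over a compact subgroup of $U_r$.

For $x\in G_{r-1}$ put $\hat\varphi(z,x)=\int\varphi(u_yx)\psi(yz)dy$. At $p=h\in G_{r-1}$ the inner integral is
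$$|\det h|^{-1}\int_{U_{r-1}}\hat\varphi(h^{-1}e_1,h^{-1}uh)\theta(u)^{-1}du .$$
Apply \eqref{fib}, and then the induction hypothesis to $x\mapsto\hat\varphi(z,\kappa_z^{-1}x\kappa_z)$. By Tonelli's theorem the total is $\int\hat\varphi(z,1)dz=\varphi(1)$.
\end{proof}

For $C\subset U_r$ compact and open, put $W_C(g)=\int_CW(gv)\theta(v)^{-1}dv$. For $z\in F^r$ put
$$\eta_l(z)=\int_{\|y\|\le q^l}\psi\big(y(e_1-z)\big)dy=q^{lr}1_{\|z-e_1\|\le q^{-l}} .$$

\begin{lem}\label{loc}
Let $K\subset G_r$ be a compact open subgroup and let $\Omega\subset U_r$ be compact. There is a compact open set $C\supset\Omega$, stable under conjugation by the diagonal matrices of $GL(r,\cO)$, such that the following holds for all large $l$. If $W$ and $W'$ are right $K$-invariant Whittaker functions for $\theta$ and $\theta^{-1}$, then $W_C(h)W'(h)\eta_l(h^{-1}e_1)$ is supported in a compact subset of $U_r\bs G_r$ on which $|\det h|=1$, and its integral is $W(1)W'(1)$.
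\end{lem}
\begin{proof}
For $r=1$ take $C=\{1\}$. For $r>1$ take $C',l'$ from the lemma for $r-1$, so large that $C=\{u_yv:\|y\|\le q^{l'},\ v\in C'\}$ contains $\Omega$. For $h\in G_{r-1}$ we have $hu_y=u_{yh^{-1}}h$, so $W_C(h)=\eta_{l'}(h^{-1}e_1)W_{C'}(h)$. Hence $W_CW'$ has compact support in $U_r\bs Q_r$, contained in $|\det|=1$, and its integral there is $W(1)W'(1)$. If $l$ is large in terms of $K$ and $C$, then $W_CW'$ is right invariant under $\kappa_z$ whenever $\eta_l(z)\ne0$. Now use \eqref{fib}.
\end{proof}

Fix $n\ge m\ge1$ and put $G=G_n\times G_m$, $U=U_n\times U_m$ and $Q=Q_n\times Q_m$. We extend $\chi$ additively to $U$, and with it $\theta$. For an irreducible representation $\pi\otimes\pi'$ of $G$, let $\gamma$ be the factor of~\cite{jpss} and put
$$\Gamma(s)=\gamma(1-s,\pi^\vee\times\pi'^\vee,\psi)=\gamma(s,\pi\times\pi',\psi^{-1})^{-1}=\sum_k\Gamma_kq^{-ks},$$
the expansion being for large $\Re s$. By multiplicativity, on each Bernstein component $\Gamma(s)$ is a product of fixed rational functions of $q^{-s}$, with $s$ shifted by the unramified parameters. So each $\Gamma_k$ lies in the Bernstein centre~\cite{be} and acts on every smooth representation. Letting $G$ act on $C_c^\infty(G)$ by right translation, we obtain invariant distributions $\Phi_k(\varphi)=(\Gamma_k\varphi)(1)$. The behaviour of $\Gamma$ under twisting by characters shows that $\Phi_k$ is supported on the part of
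$$G^0=\{(g,g')\in G:\det g=\det g'\}$$
where $|\det g|=q^{-k}$. The {\em kernel} is $\Phi=\sum_k\Phi_k$. Up to normalization it is the distribution $\Phi_\rho$ of~\cite{bk} and $\mathrm J^\rho_\psi$ of~\cite{ln}.

For $g\in G_m$ and an $(n-m)\times m$ matrix $Y$, put
$$Z=\begin{pmatrix}g\\Y\end{pmatrix},\qquad M(g,Y)=\begin{pmatrix}0&g\\I_{n-m}&Y\end{pmatrix},\qquad\iota(g)=\begin{pmatrix}I_{n-m}&0\\0&g\end{pmatrix},$$
and let $y$ be the last row of $Z$. Let $\pi,\pi'$ be generic, and let $W,W'$ lie in their Whittaker models for $\theta$ and $\theta^{-1}$. Let $\epsilon$ be the value of the central character of $\pi'$ at $(-1)^{n-1}$. The local functional equation~\cite[Theorem 2.7]{jpss} gives the following identity of rational functions:
\begin{multline}\label{fe}
\int_{U_m\bs G_m}\int W(M(g,Y))W'(g)\psi(y_1)1_{\|y\|\le q^l}|\det g|^{s-\frac{n-m}2}dY\,dg\\
=\epsilon\,\Gamma(s)\int_{U_m\bs G_m}W(\iota(h))W'(h)\eta_l(h^{-1}e_1)|\det h|^{s-1+\frac{n-m}2}dh .
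\end{multline}
The left side converges absolutely for large $\Re s$, and the right side for large $-\Re s$.

Indeed, use that theorem with the character $\psi^{-1}$, and substitute $h=w\,{}^tg^{-1}$ in the dual integral, where $w$ is the antidiagonal permutation matrix. For $m=n$, the Schwartz function $\psi(y_1)1_{\|y\|\le q^l}$ gives \eqref{fe}. For $m<n$, take the integral with index $j=n-m-1$ and translate $W$ on the right by $M(I,0)$. This gives \eqref{fe} with $y=0$ on the left and without $\eta_l$ on the right. Now integrate the right translates of $W$ by $\diag(I_{n-m-1},u_y)$ against $\psi(y_1)1_{\|y\|\le q^l}\,dy$.

\section{Bidiagonal matrices and local moves}\label{s3}

Let $\X$ be the torus of $n\times m$ matrices $X=(x_{ij})$ with nonzero entries. With $E(x)$ as in the introduction, put
$$B=E(x_{\cdot1})\cdots E(x_{\cdot m}),\qquad B'=E(x_{1\cdot})\cdots E(x_{n\cdot}),\qquad\bB=(B,B').$$
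These matrices are lower triangular. Their diagonals are the row products $t=(t_i)$ and the column products $t'=(t'_j)$. Put
$$f=\sum_{ij}x_{ij},\qquad\delta=\prod_{ij}x_{ij},\qquad\omega_0=\bigwedge_{ij}\frac{dx_{ij}}{x_{ij}},\qquad\nu=\prod_{ij}x_{ij}^{\,i+j-2}\;\omega_0,$$
and $\varepsilon=\diag(1,-1,1,\ldots)$.

Consider arrays $z(i,j)$, with $0\le i\le n$, $0\le j\le m$ and $(i,j)\ne(0,0)$, which satisfy
\begin{equation}\label{lat}
z(i,j-1)=z(i-1,j)+x_{ij}z(i,j),\qquad1\le i\le n,\quad1\le j\le m.
\end{equation}
Such an array is determined by its {\em inputs} $z(0,j)$ and $z(i,m)$. Call $z(i,0)$ and $z(n,j)$ the {\em outputs}, and order both lists by the sum of the two indices. Solving \eqref{lat} column by column, we see that the matrix $T$ taking inputs to outputs is a product of the elementary matrices $I+x_{ij}e_{i+j-1,i+j}$, each used once. Hence $T\in U_{n+m}$, the entry $T_{ab}$ is homogeneous of degree $b-a$ in $X$, and $\chi(T)=f$. Define $u\in U_n$, $v\in U_m$ and $Z=\binom gY$ by
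$$T=\begin{pmatrix}u&uZv\\0&v\end{pmatrix},$$
and let $y$ again be the last row of $Z$.

The next two theorems are counterparts of \cite[Theorems 3.2 and 3.1]{osz}, in the coordinates of \eqref{fe}.

\begin{thm}\label{ident}
We have
$$B=u\,M(g,Y)\,\iota(v),\qquad g=(-1)^{n-1}\varepsilon B'\varepsilon,\qquad f=\chi(u)+y_1+\chi(v).$$
\end{thm}
\begin{proof}
The third identity is $\chi(T)=f$. If $z(0,\cdot)=0$, then \eqref{lat} reads $z(\cdot,j-1)=E(x_{\cdot j})z(\cdot,j)$. So $B$ consists of the last $n$ columns of $(u\ \ uZv)$, which is the first identity.

Suppose instead that $z(\cdot,0)=0$, and put $\mu=z(n,\cdot)$. By the definition of $T$, the vector of inputs is
\begin{equation}\label{inputs}
\begin{pmatrix}-Z\\v^{-1}\end{pmatrix}\mu .
\end{equation}
In particular $z(0,\cdot)=-g\mu$. But now \eqref{lat} reads $z(i-1,\cdot)=-\varepsilon E(x_{i\cdot})\varepsilon\,z(i,\cdot)$, so $z(0,\cdot)=(-1)^n\varepsilon B'\varepsilon\mu$. This is the second identity.
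\end{proof}

For example, if $n=m=2$ the factorization of $B$ is
$$\begin{pmatrix}x_{11}x_{12}&0\\x_{12}+x_{21}&x_{21}x_{22}\end{pmatrix}
=\begin{pmatrix}1&x_{11}\\0&1\end{pmatrix}
\begin{pmatrix}-x_{11}x_{21}&0\\x_{12}+x_{21}&-x_{12}x_{22}\end{pmatrix}
\begin{pmatrix}1&x_{22}\\0&1\end{pmatrix}.$$

\begin{thm}\label{jac}
The map $X\mapsto(g,Y,v)$ is birational onto the space of triples with $g$ lower triangular and $v\in U_m$. Its Jacobian is $\pm\prod_{ij}x_{ij}^{\,i-1}$.
\end{thm}
\begin{proof}
For solutions with $z(\cdot,0)=0$, write $z(i,j)=r(i,j)\mu$, where $r(i,j)$ is a row vector. Then $r(i,0)=0$, $r(n,j)={}^te_j$ and
\begin{equation}\label{move}
r(i-1,j)=r(i,j-1)-x_{ij}r(i,j).
\end{equation}
By induction, $r(i,j)$ vanishes outside the positions $i+j-n,\ldots,j$. It equals $1$ in position $i+j-n$, if that position exists, and it equals $\pm\prod_{i'>i}x_{i'j}$ in position $j$. Call its entries in the positions $a\ge1$ with $i+j-n<a\le j$ {\em free}. The free positions of $r(i-1,j)$ are those of $r(i,j-1)$ together with $j$.

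Start with the coordinates $x_{ij}$. For $i=n,\ldots,1$, and for each $i$ in the order $j=1,\ldots,m$, replace $x_{ij}$ and the free entries of $r(i,j-1)$ by the free entries of $r(i-1,j)$. The free entries of $r(i,j)$ are among the coordinates at this step and are left unchanged. By \eqref{move} the step is a triangular birational substitution with Jacobian $\pm r(i,j)_j$. The product of these Jacobians is $\pm\prod x_{ij}^{\,i-1}$.

The final coordinates are the free entries of the vectors $r(0,j)$ and $r(i,m)$. By \eqref{inputs} these are the nontrivial entries of $-g$, $-Y$ and $v^{-1}$. Inversion on $U_m$ has Jacobian $\pm1$.
\end{proof}

\begin{cor}\label{inj}
$X$ is a rational function of $\bB(X)$.
\end{cor}
\begin{proof}
The matrix $B'$ determines $g$. Split $B$ into blocks $B_{ab}$ of the same sizes as those of $M(g,Y)$, and let $u_1$ be the upper left $m\times m$ block of $u$. Theorem~\ref{ident} gives $B_{21}^{-1}B_{22}=Yv$ and $B_{12}-B_{11}B_{21}^{-1}B_{22}=u_1gv$. A generic $g$ lies in the open Bruhat cell, on which $U_m\times U_m$ acts freely. So $v$, and then $Y$, are determined.
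\end{proof}

\section{Gamma factors as integrals over the torus}\label{s4}

For $C\subset U_m$ compact and open and $l\ge0$, put
$$\X(C,l)=\{X\in\X(F):\ v\in C,\ \|y\|\le q^l\}.$$
The entries of $v$ and $y$ are homogeneous in $X$, and $v_{ab}$ has degree $b-a$. So for $C$ as in Lemma~\ref{loc}, the set $\X(C,l)$ is stable under multiplication by $\cO^\times$.

\begin{thm}\label{whit}
Let $K\subset G$ be a compact open subgroup. Every compact subset of $\X(F)$ lies in an $\cO^\times$-stable set $\X(C,l)$ with the following property. For all $k$ and all right $K$-invariant $\theta$-Whittaker functions $W$ on $G$,
\begin{equation}\label{wf}
(\Gamma_kW)(1)=\int_{\X(C,l),\ |\delta|=q^{-k}}W(\bB(X))\,\psi(f)\,|\delta|^{1-\frac{m+n}2}|\nu| .
\end{equation}
The integrand is supported in a set of finite measure which depends only on $K,C,l,k$.
\end{thm}
We call such a set $\X(C,l)$ {\em adapted} to $K$.
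\begin{proof}
We may assume that $K=K_1\times K_2$. Choose $C$ and $l$ by Lemma~\ref{loc}, with $r=m$ and the group $\iota^{-1}(K_1)\cap\varepsilon K_2\varepsilon$. By \eqref{meas} and Theorem~\ref{jac},
$$|\det g|^{-\frac{n-m}2}dg\,dY\,dv=\prod_{ij}|x_{ij}|^{(j-1-m)+(i-1)-\frac{n-m}2}dx_{ij}=|\delta|^{1-\frac{m+n}2}|\nu| .$$
So by Theorem~\ref{ident} the right side of \eqref{wf} equals
\begin{equation}\label{wf2}
\int W\big(M(g,Y)\iota(v),\,(-1)^{n-1}\varepsilon g\varepsilon\big)\,\psi\big(y_1+\chi(v)\big)\,|\det g|^{-\frac{n-m}2}dg\,dY\,dv,
\end{equation}
taken over $g\in U_m\bs G_m$ with $|\det g|=q^{-k}$, over $Y$ with $\|y\|\le q^l$, and over $v\in C$.

The integrand has compact support, uniformly in $W$. Indeed, where it is nonzero, the last row of $M(g,Y)$ is bounded and its determinant has fixed absolute value. By \eqref{supp}, $M(g,Y)$ lies in a compact subset of $U_n\bs G_n$. The entries of $Y$ are, up to sign, maximal minors of its last $n-m$ rows, so $Y$ is bounded. Then $M(g,0)$ lies in a compact subset of $U_n\bs G_n$, and so $g$ lies in a compact subset of $U_m\bs G_m$.

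Suppose that $W=W_1\otimes W_2$ lies in the Whittaker model of an irreducible generic representation. Apply \eqref{fe} to $(W_1)_{\iota(C)}$ and $W'(g)=W_2(\varepsilon g\varepsilon)$, and multiply by $\epsilon$. By Lemma~\ref{loc} the right side becomes $\Gamma(s)W(1)$. The coefficient of $q^{-ks}$ on the left is \eqref{wf2}. This proves \eqref{wf} for such $W$.

In general, the difference of the two sides of \eqref{wf} is $\int_{U\bs G}WH$, for a fixed right $K$-invariant $\theta^{-1}$-Whittaker function $H$ of compact support modulo $U$. We have shown that $H$ pairs to zero with the Whittaker model of every irreducible generic representation. By the completeness lemma of~\cite[\S3]{cond}, applied to each factor of $G$, such an $H$ is zero.
\end{proof}

\section{The birational action and Krylov determinants}\label{s5}

We first write out the unipotent crystal structure~\cite{bek} on $\X$. Let $\sx_i(a)=I+ae_{i,i+1}$, where $i<n$. Given $X$ and a scalar $a_m$, define for $j=m,\ldots,1$
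\begin{equation}\label{cm}
\tilde x_{i+1,j}=x_{i+1,j}-a_j,\qquad\tilde x_{ij}=\frac{x_{ij}x_{i+1,j}}{\tilde x_{i+1,j}},\qquad a_{j-1}=\tilde x_{ij}-x_{ij},
\end{equation}
and leave the other rows unchanged.

\begin{lem}\label{crys}
For fixed $a_m$, the map $X\mapsto\tilde X$ is birational and preserves $\nu$. Moreover
$$\sx_i(a_0)B(X)=B(\tilde X)\sx_i(a_m),\qquad B'(\tilde X)=B'(X),\qquad f(\tilde X)=f(X)+a_0-a_m .$$
\end{lem}
\begin{proof}
Step $j$ preserves the product $x_{ij}x_{i+1,j}$, and translates $x_{i+1,j}$ by a function of the other columns. So it is birational and preserves $x_{ij}^{\,i}x_{i+1,j}^{\,i+1}\,d\log x_{ij}\wedge d\log x_{i+1,j}$, and hence $\nu$. Multiplying matrices gives $\sx_i(a_{j-1})E(x_{\cdot j})=E(\tilde x_{\cdot j})\sx_i(a_j)$, and the first identity follows. The nonconstant entries of $E(x_{i\cdot})E(x_{i+1,\cdot})$ are $x_{ij}x_{i+1,j}$ and $x_{i+1,j}+x_{i,j+1}$, and these are unchanged. The third identity is a telescoping sum.
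\end{proof}

Transposing $X$ gives similar moves on columns. Let $\cS\subset G$ be the closure of $U\bB(\X)$. By Corollary~\ref{inj}, $(u,X)\mapsto u\bB(X)$ is a birational chart on $\cS$. In this chart put $\bff=\chi(u)+f(X)$. The $\sx_i(a)$ generate $U_n$, and likewise for $U_m$. So Lemma~\ref{crys} shows that $\cS$ and the form $du\wedge\nu$ are invariant under left and right translation by $U$, and that
$$\bff(u_1\sigma u_2)=\chi(u_1)+\bff(\sigma)+\chi(u_2),\qquad\sigma\in\cS .$$
In particular, $\bff$ and $du\wedge\nu$ are invariant under conjugation by $U$.

The $2\times2$ block in rows and columns $i,i+1$ of the first identity of Lemma~\ref{crys} gives $\tilde t_i=t_i+a_0B_{i+1,i}$ and $\tilde t_ia_m=a_0t_{i+1}$. Hence $a_0=a_m$ when both are equal to
$$a=(t_{i+1}-t_i)/B_{i+1,i}.$$
Let $s_i$ be the move with this parameter. It is an involution which exchanges $t_i$ and $t_{i+1}$, preserves $f$ and $B'$, and conjugates $B$ by $\sx_i(a)$. It is the map of~\cite[\S8]{bk}, recalled in~\cite[\S3]{et}, and is now known as the geometric $R$-matrix. Define $s'_j$ on columns in the same way.

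For an $r\times r$ matrix $g$ put $D(g)=\det(e_1,ge_1,\ldots,g^{r-1}e_1)$. Then
\begin{equation}\label{kry}
D(p^{-1}gp)=D(g)/\det p,\qquad p\in Q_r.
\end{equation}
So $D=D(B)$ and $D'=D(B')$ are invariant under the $s_i$ and $s'_j$. They are not identically zero. Indeed $D(E(x))=1$, and $B$ is asymptotically proportional to $E(x_{\cdot1})$ when all entries in the other columns are equal and tend to infinity. Put
$$\Delta=\prod_{i<j}(t_j-t_i)\prod_{i<j}(t'_j-t'_i),\qquad\omega=\Delta\,\omega_0 .$$

Let $\fc$ be the space of pairs of monic polynomials of degrees $n$ and $m$ with nonzero constant terms, and let $\ch:G\to\fc$ be the characteristic polynomial map. Let $\varpi_c$ be the form on the fibre over $c$ obtained by dividing $\bigwedge dg_{ij}\wedge\bigwedge dg'_{ij}$ by the wedge $dc$ of the differentials of all the coefficients. Finally, let $Q^-$ be the lower triangular part of $Q$, with the form $dp$ given by \eqref{meas}, and put
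$$\cZ=Q^-\times\cS,\qquad\Omega=dp\wedge du\wedge\nu .$$

\begin{prop}\label{desc}
The maps $s_i,s'_j$ generate a faithful birational action of $\fS=S_n\times S_m$ on $\X$ which preserves $\omega$. Let $\Y$ be the quotient, with the map $\ch:\Y\to\fc$ induced by $\ch\circ\bB$. There is a birational equivalence, defined over $F$,
$$\cZ\ \simeq\ G\times_\fc\Y,$$
under which the first coordinate of $(p,\sigma)$ is $p^{-1}\sigma p$. It takes $\bff$ to $f$, the Krylov determinants of the two components of $\sigma$ to $D$ and $D'$, and $\Omega$ to $\pm\varpi_c\wedge\omega/(DD')$.
\end{prop}
\begin{proof}
Define $\lambda:U\times\X\to\cS$ by $\lambda(u_0,X)=u_0\bB(X)u_0^{-1}$. Lift $s_i$ to $(u_0,X)\mapsto(u_0\sx_i(-a),s_iX)$, and lift $s_j'$ similarly. These lifts preserve $\lambda$.

A generic point $(u_0,X)$ is determined by its image $\sigma$ and the ordering $(t,t')$ of the eigenvalues. For the ordering determines a pair of flags stable under $\sigma$, which is the translate by $u_0$ of the pair of flags fixed by lower triangular matrices. This determines $u_0$, and then $X$ by Corollary~\ref{inj}. The group generated by the lifts realizes every ordering. So this group is $\fS$, and since the dimensions agree, $\lambda$ is generically a Galois cover with group $\fS$.

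We claim that
\begin{equation}\label{pull}
\lambda^*(du\wedge\nu)=\pm du_0\wedge\omega .
\end{equation}
Both sides are invariant under left translation of $u_0$, so we may compute at $u_0=1$. There, varying $X$ does not change $u$. Varying $u_0$ in the direction $\xi$ changes $u$ by the strictly upper triangular part of $\xi-\bB\xi\bB^{-1}$. The Jacobian is therefore $\prod_{i<j}(1-t_i/t_j)\prod_{i<j}(1-t'_i/t'_j)$. Since $\nu=\prod t_i^{\,i-1}\prod t_j'^{\,j-1}\omega_0$, this proves \eqref{pull}. The left side of \eqref{pull} is $\fS$-invariant and $du_0$ is translation invariant, so $\omega$ is $\fS$-invariant.

Write a generic element of $Q$ as $\tilde p=u_0^{-1}p$ with $p\in Q^-$. Then $(\tilde p,X)\mapsto(p,\lambda(u_0,X))$ identifies $\cZ$ with $(Q\times\X)/\fS$. The pullback of $\Omega$ is $\pm d\tilde p\wedge\omega$, where $d\tilde p$ is the right invariant form, and $p^{-1}\sigma p=\tilde p^{-1}\bB(X)\tilde p$.

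Now let $C_c$ be the $r\times r$ companion matrix with characteristic polynomial $c$. The map $(\tilde p,c)\mapsto\tilde p^{-1}C_c\tilde p$ is an isomorphism over $\mathbb Z$ from $Q_r\times\mathbb A^r$ onto the matrices with $D(g)\ne0$. Its inverse is given by $\tilde p^{-1}=(e_1,ge_1,\ldots,g^{r-1}e_1)$. The pullback of $\bigwedge dg_{ij}$ is right invariant and nowhere zero over $\mathbb Z$, so it is $\pm d\tilde p\wedge dc$. If we replace $C_c$ by $b=p_0^{-1}C_cp_0$, then $\tilde p$ is translated on the left by $p_0$. This multiplies $d\tilde p$ by $(\det p_0)^{-1}=D(b)$.

It follows that $(\tilde p,X)\mapsto(\tilde p^{-1}\bB(X)\tilde p,X)$ is birational onto $G\times_\fc\X$, and that $\varpi_c$ pulls back to $\pm DD'\,d\tilde p$. Under this map $\fS$ acts on the second factor only. Passing to the quotient gives the equivalence and the formula for $\Omega$. The remaining assertions hold because $\bff$ and the Krylov determinants are invariant under conjugation by $U$.
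\end{proof}

\section{The Fourier kernel}\label{s6}

Lemma~\ref{inv} and Theorem~\ref{whit} already determine $\Phi$ on all test functions.

\begin{thm}\label{alltest}
Let $\varphi\in C_c^\infty(G)$ be right $K$-invariant. For $p\in Q$, choose $\X(C,l)$ adapted to $pKp^{-1}$ and put
$$I(p)=\int_{\X(C,l),\ |\delta|=q^{-k}}\int_U\varphi\big(p^{-1}u\bB(X)p\big)\,\psi(\bff)\,|\delta|^{1-\frac{m+n}2}\,du\,|\nu| .$$
Then $I(p)$ does not depend on this choice, and $\Phi_k(\varphi)=\int_{U\bs Q}I(p)\,dp$, the integral being absolutely convergent. Moreover $I(p_1,p_2)=0$ if $|\det p_1|$ or $|\det p_2|$ is sufficiently small.
\end{thm}
\begin{proof}
The function $W^p_\varphi(x)=\int_U\varphi(p^{-1}uxp)\theta(u)^{-1}du$ is a $\theta$-Whittaker function, right invariant under $pKp^{-1}$. The map $\varphi\mapsto W_\varphi^p$ commutes with the Bernstein centre. By Theorem~\ref{whit}, $I(p)=W^p_{\Gamma_k\varphi}(1)$. Now apply Lemma~\ref{inv} to $\Gamma_k\varphi$, in each factor of $Q$.

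The number $I(p)$ is also the value at $x=p$ of the right $K$-invariant Whittaker function $x\mapsto\int_U(\Gamma_k\varphi)(p^{-1}ux)\theta(u)^{-1}du$. Each component of $p$ has an Iwasawa decomposition with $a_1=1$. So the last assertion follows from \eqref{supp}.
\end{proof}

To remove the choices we need a finiteness property. Criteria of this kind, and the regularization by truncating $f$, go back to~\cite{bk}. The image of $\Y$ lies in the hypersurface $\fc^0=\ch(G^0)$, and we write $\delta$ also for the common determinant on $\fc^0$ and $G^0$.

\begin{lem}\label{bdd}
If $V\subset\fc^0(F)$ is compact, the set of points of $\Y(F)$ over $V$ with $|f|\le q^N$ has finite $|\omega|$-measure.
\end{lem}
\begin{proof}
By resolution of singularities, choose a smooth model of $\Y$ on which $(\ch,f)$ is a proper morphism to $\fc^0\times\mathbb A^1$. The set is then compact, so it suffices to show that $\omega$ has no pole. Take a prime divisor, and extend its valuation to a normalized valuation $w$ of $F(\X)$. The order of $\omega$ plus one is multiplied by the ramification index, so it suffices to show that $\omega$ is regular at $w$.

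The $t_i$ and $t'_j$ are integral at $w$, and $\delta$ is a unit. So $w(t_i)=w(t'_j)=0$ and $w(\Delta)\ge0$. Also $w(f)\ge0$. If all $w(x_{ij})$ vanish, then $\omega_0$ is regular and we are done.

Otherwise $\min w(x_{ij})<0$, since $w(t_i)=0$ for all $i$. Choose a basis $z_1,\ldots,z_{mn}$ of the characters of $\X$ with $w(z_a)=0$ for $a<mn$. Then $\omega_0=\pm\bigwedge d\log z_a$ has at most a simple pole, and its residue is a multiple of $\bigwedge_{a<mn}d\log\bar z_a$, where the bar denotes the image in the residue field. Since $w(f)\ge0$, the terms of $f$ of least valuation cancel to leading order. Dividing by one of them gives a nontrivial Laurent polynomial relation among the $\bar z_a$, $a<mn$. So the residue vanishes and $\omega_0$ is regular.
\end{proof}

Let $G^{\rm reg}$ be the set of pairs of regular matrices, that is, matrices having a cyclic vector. On this set $\ch$ is a submersion. For $\varphi\in C_c^\infty(G^{\rm reg})$, the orbital integral $O_\varphi(c)=\int_{\ch^{-1}(c)}\varphi\,|\varpi_c|$ is therefore locally constant with compact support.

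Let $d\fc$ be the wedge of $d\delta/\delta$ with the differentials of the remaining $m+n-2$ coefficients on $\fc^0$. The Haar measure $d^0g=dg\,dg'/d^\times(\det g'/\det g)$ on $G^0$ satisfies
\begin{equation}\label{haar}
\int_{G^0}\varphi\,d^0g=\int_{\fc^0(F)}O_\varphi\,|\delta|^{2-m-n}|d\fc| .
\end{equation}
Put $\omega_c=\omega/d\fc$, a form on the fibre $\Y_c$. On the diagonal torus of $G^0$, $d\fc$ is $\Delta$ times the invariant form. So for split $c$ with distinct roots, $\Y_c$ is a fibre of $X\mapsto(t,t')$ and $\omega_c$ is its invariant form. Define
$$\Y_N=\{|f|\le q^N,\ |D|\ge q^{-N},\ |D'|\ge q^{-N}\}\subset\Y(F),\qquad
J_N(c)=\int_{\Y_c(F)\cap\Y_N}\psi(f)\frac{|\omega_c|}{|DD'|}.$$
By Lemma~\ref{bdd}, $J_N$ is locally integrable on $\fc^0(F)$. The following is our main result.

\begin{thm}\label{kernel}
Let $\varphi\in C_c^\infty(G^{\rm reg})$. For all sufficiently large $N$,
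$$\Phi(\varphi)=\int_{G^0}\varphi(g,g')\,|\det g|^{\frac{m+n-2}2}\,J_N(\ch(g,g'))\,d^0g .$$
\end{thm}
\begin{proof}
Both sides are invariant under conjugation of $\varphi$, and every regular matrix is conjugate to one with nonzero Krylov determinant. By a partition of unity we may assume that on the support of $\varphi$
$$|\det g|=q^{-k},\qquad|D(g)|=q^{-e},\qquad|D(g')|=q^{-e'}$$
for some integers $k,e,e'$. Put
$$P_N=\{(p_1,p_2)\in Q^-:\ |\det p_1|\ge q^{e-N},\ |\det p_2|\ge q^{e'-N}\}.$$
Take $N\ge1$ so large that $I$ vanishes on $Q^-\setminus P_N$, and that $\varphi$ is invariant under the central elements $(a^m,a^n)$ with $a\in1+\mathfrak p^N$.

For $a\in\cO^\times$ let $\rho(a)\in Q^-$ be the pair of diagonal matrices with entries $1,a^{-1},a^{-2},\ldots$. Then $\bB(aX)=(a^m,a^n)\rho(a)\bB(X)\rho(a)^{-1}$. The action
\begin{equation}\label{scale}
(p,u,X)\mapsto\big(\rho(a)p,\ \rho(a)u\rho(a)^{-1},\ aX\big)
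\end{equation}
preserves $|\Omega|$ and $|\delta|$. It multiplies $\bff$ by $a$, and $p^{-1}u\bB(X)p$ by $(a^m,a^n)$.

Exhaust $P_N$ by increasing compact open sets $A_j$ which are stable under $\rho(\cO^\times)$. Let $\varphi$ be right $K$-invariant. Choose $\X_j$ adapted to the open group $\bigcap_{p\in A_j}pKp^{-1}$ and containing the $j$th member of an exhaustion of $\X(F)$ by compact sets. By Theorem~\ref{alltest},
$$\Phi(\varphi)=\lim_j\int_{A_j\times U\times\X_j}\varphi\big(p^{-1}u\bB(X)p\big)\,\psi(\bff)\,|\delta|^{1-\frac{m+n}2}|\Omega| .$$
Each of these integrals converges absolutely. Indeed, $\int_U|\varphi(p^{-1}uxp)|du$ is bounded and has compact support modulo $U$, uniformly for $p\in A_j$, and the support argument of Theorem~\ref{whit} applies. Each domain is stable under \eqref{scale}. Averaging over $a\in1+\mathfrak p^N$ replaces $\psi(\bff)$ by $\psi(\bff)1_{|\bff|\le q^N}$.

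Now use Proposition~\ref{desc}. By \eqref{kry}, on the support of the integrand the condition $p\in P_N$ means that $|D|\ge q^{-N}$ and $|D'|\ge q^{-N}$. So the integral of the absolute value of the truncated integrand over $P_N\times U\times\X(F)$ is
$$\int_{\Y_N}(O_{|\varphi|}\circ\ch)\,|\delta|^{1-\frac{m+n}2}\frac{|\omega|}{|DD'|},$$
which is finite by Lemma~\ref{bdd}. By dominated convergence,
$$\Phi(\varphi)=\int_{\Y_N}(O_\varphi\circ\ch)\,\psi(f)\,|\delta|^{1-\frac{m+n}2}\frac{|\omega|}{|DD'|}.$$
Integrating first over the fibres $\Y_c$ and using \eqref{haar} gives the result.
\end{proof}

\begin{thm}\label{smooth}
There is a dense Zariski open set $\fc^1\subset\fc^0$ on whose $F$-points $J_N$ is locally uniformly independent of $N$ for large $N$. The limit $J$ is locally constant, and over $\fc^1$ we have $\Phi=|\delta|^{(m+n-2)/2}(J\circ\ch)\,d^0g$.
\end{thm}
\begin{proof}
Choose a smooth model of $\Y$, proper over $\fc^0$, on which $f$ is a morphism to $\mathbb P^1$ and the divisors of $f,D,D',\omega$ are contained in a strict normal crossings divisor. By generic smoothness there is a dense open set $\fc^1$ over which this model, and all intersections of components of the divisor, are smooth. We take $\fc^1$ inside the locus of polynomials with distinct roots.

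Fix $c_0\in\fc^1(F)$. Each $F$-point above $c_0$ has an analytic chart $(c,z)$ in which $|D|$, $|D'|$ and $|\omega_c/dz|$ are constants times monomials in the $|z_i|$. If $f$ is finite at the point, shrink the chart until $f$ is constant modulo $\cO$. Otherwise $f$ is a unit times a nontrivial monomial in the $z_i^{-1}$. After extracting a root we can absorb the unit, up to a constant, into one of the $z_i$. In both cases the integrand of $J_N$, including the truncation, does not depend on $c$, for any $N\ge0$.

By properness, finitely many compact open product charts cover the preimage of a neighbourhood $V$ of $c_0$. After shrinking $V$ we can replace them by disjoint sets, each a product with $V$ in its own coordinates. So every $J_N$ is constant on $V$. The same holds for the integral of the absolute value, which is therefore finite by Lemma~\ref{bdd}. Apply Theorem~\ref{kernel} to a function $\varphi\ge0$ supported over a small neighbourhood of $c_0$, with $\int_{G^0}\varphi\,d^0g>0$. This shows that $J_N(c_0)$ is eventually constant, and the rest follows.
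\end{proof}

If $m=1$, then $D=D'=1$ and $\Y_c$ is a point. We recover the Godement--Jacquet kernel $\psi(\tr g)|\det g|^{(n-1)/2}$. The next case is also elementary.

\begin{cor}\label{two}
Let $m=n=2$ and $\tau=\tr g+\tr g'$. On the regular set, for $\tau\ne0$, the kernel is $|\det g|\,J\,d^0g$ with
$$J=\int_{F^\times}\psi\Big(x+\frac\tau x\Big)|x|^{-2}d^\times x,$$
the integral being summed over the shells $|x|=q^j$. For $0<|\tau|\le1$,
$$J=-\frac{q^2}{q+1}\,|\tau|^{-2}-\frac1{q(q+1)}-\frac1{q^3}.$$
In particular, near the regular semisimple points $(g,-g)$ the kernel is not given by a locally integrable function on $G^0$.
\end{cor}
\begin{proof}
Here $D=D'=x$, where $x=x_{12}+x_{21}$, and $\tr B+\tr B'=(x_{11}+x_{22})x$. So $f=x+\tau/x$. Since $x_{11}=(t_1+t'_1)/x$, the function $x$ is a coordinate on $\Y_c$, and $\omega_c=\pm dx/x$. The first formula follows from Theorem~\ref{kernel}.

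Let $|\tau|=q^{-r}$ with $r\ge0$. The shell $|x|=q^{-j}$ contributes $(1-q^{-1})q^{2j}$ for $0\le j\le r$. It contributes $-q^{2r+1}$ for $j=r+1$, and $-q^{-3}$ for $j=-1$. The other shells contribute nothing. Summing gives the second formula. Finally, $\tau$ is a submersion at $(g,-g)$, and $|\tau|^{-2}$ is not integrable near $0$.
\end{proof}

\section{Comparison with descent from the torus}\label{s7}

Descending the torus integral along the action of $\fS$, with no further weight, gives the distribution
$$\Phi^\flat(\varphi)=\lim_N\int_{\Y(F),\ |f|\le q^N}(O_\varphi\circ\ch)\,\psi(f)\,|\delta|^{1-\frac{m+n}2}|\omega|,\qquad\varphi\in C_c^\infty(G^{\rm reg}).$$
The integrals converge by Lemma~\ref{bdd}, and averaging over $X\mapsto aX$ shows that they are eventually constant. On split regular semisimple elements, $\Phi^\flat$ is $|\delta|^{(m+n-2)/2}$ times the kernel of the diagonal torus. This is the only property of $\Phi^\flat$ used below. If $m=1$, then $\Phi^\flat=\Phi$ on $G^{\rm reg}$.

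\begin{thm}\label{fail}
Let $n\ge m\ge2$. There are test functions $\varphi_1,\varphi_2$, supported on split regular semisimple elements with one and the same value of $|\det g|$, such that $\Phi^\flat(\varphi_i)\ne0$ and the ratios $\Phi(\varphi_i)/\Phi^\flat(\varphi_i)$ are distinct positive numbers. In particular, $\Phi$ is not the product of $\Phi^\flat$ with a function of $|\det g|$.
\end{thm}
\begin{proof}
Choose integers
$$2\le a_1<b_1<a_2<\cdots<a_n<b_2<\cdots<b_m,\qquad b_1-a_1>n,$$
and unitary characters $\xi_i,\xi'_j$ of $F^\times$ with conductor exponents $a_i,b_j$. Then $\xi_i\xi'_j$ has conductor exponent $e_{ij}=\max(a_i,b_j)$. The integral of $\xi_i\xi'_j(x)\psi(x)\,d^\times x$ over a shell vanishes except for $|x|=q^{e_{ij}}$. There it is the nonzero Gauss sum $\Gamma(0,\xi_i\xi'_j)$. Let $\mathcal G$ be the product of these sums.

Put $S=b_2+\cdots+b_m$. The row and column sums of $(e_{ij})$ are
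$$r_1=b_1+S,\quad r_i=a_i+S\ \ (i\ge2),\qquad r'_1=b_1+a_2+\cdots+a_n,\quad r'_j=nb_j\ \ (j\ge2).$$
Both sequences are strictly increasing. Let $\mathcal A$ be the set of diagonal pairs with $|t_i|=q^{r_i}$ and $|t'_j|=q^{r'_j}$. The map $\ch$ is an open embedding on $\mathcal A$, and $|\Delta|=q^{\sum(i-1)r_i+\sum(j-1)r'_j}$ there. Choose $\varphi$ supported over $\ch(\mathcal A)$ with
$$O_\varphi(\ch(t,t'))=\xi(t,t'):=\prod_i\xi_i(t_i)\prod_j\xi'_j(t'_j),\qquad(t,t')\in\mathcal A .$$

Over $\ch(\mathcal A)$, the set $\Y(F)$ is identified with the set of $X$ for which $(t,t')\in\mathcal A$. Decompose it according to the absolute values of the $x_{ij}$. Each piece is compact and stable under $\cO^\times$. For $N\ge b_m$, averaging over $1+\mathfrak p^N$ removes the truncation on each piece, and leaves a product of integrals over shells. Hence
$$\Phi^\flat(\varphi)=|\delta|^{1-\frac{m+n}2}\,|\Delta|\,\mathcal G .$$

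Let $k=-\sum r_i$. The Plancherel formula~\cite{wa} gives $\Phi(\varphi)=\int\Gamma_k(\Pi)\tr\Pi^\vee(\varphi)\,d\mu(\Pi)$. The elements of $\mathcal A$ strictly contract $U$. So by Casselman's theorem~\cite{ca}, the character of $\Pi^\vee$ on $\mathcal A$ is $|\delta|^{(m+n-2)/2}|\Delta|^{-1}$ times the character $\Theta$ of its normalized Jacquet module. Hence
$$\tr\Pi^\vee(\varphi)=|\delta|^{1-\frac{m+n}2}\int_{\mathcal A}\Theta\,\xi\,d^\times t\,d^\times t' .$$
For tempered $\Pi$ this vanishes unless $\Pi$ is the irreducible principal series induced from $\xi\lambda$, with $\lambda$ unramified and unitary. In that case the integral is $\mathrm{vol}(\mathcal A)\lambda(\mathcal A)^{-1}$, because the $\xi_i$ have distinct restrictions to $\cO^\times$, as do the $\xi'_j$. Also $\Gamma_k(\Pi)=\mathcal G\,\lambda(\mathcal A)$.

The Plancherel density of a principal series is a constant times the product of $|\gamma(0,\zeta,\psi)|^2$ over the ratios $\zeta$ of the inducing characters attached to positive roots~\cite{sh}. For ramified $\zeta$ this factor is $q$ to the power of the conductor exponent. On our component the density is therefore a constant times $q^{\sum(i-1)a_i+\sum(j-1)b_j}$. So, with $\kappa>0$ depending only on $F,m,n$,
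$$\frac{\Phi(\varphi)}{\Phi^\flat(\varphi)}=\kappa\,q^{\sum(i-1)(a_i-r_i)+\sum(j-1)(b_j-r'_j)}=\kappa\,q^{-\binom n2S-(n-1)\sum_j(j-1)b_j}.$$
Now repeat the construction with $b_1-n$ and $b_m+1$ in place of $b_1$ and $b_m$. The ordering of the conductors is preserved and $\sum r_i$ is unchanged, but the ratio strictly decreases.
\end{proof}

\end{document}
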